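\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[teo]{Definition}
\newtheorem{nota}[teo]{Remark}
\newtheorem{hip}[teo]{Hypothesis}
\newtheorem{notacion}[teo]{Notation}

\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\E}{\mathbb E}

\title{On the main conjecture in Vinogradov's mean value theorem\\ over function fields of small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the main conjecture in Vinogradov's mean value theorem over $\F_q[t]$ for every degree $k$ and every characteristic $p$, including $p\le k$, and we obtain an asymptotic formula above the critical exponent. The same method gives the sharp bound for the system of elementary symmetric functions, which is a different system when $p\le k$.

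\smallskip
Keywords: Vinogradov's mean value theorem, Function fields, Decoupling, Additive polynomials, Hasse derivatives.

MSC 2020: 11L07, 11P55, 11T55.
\end{abstract}

\begin{center} INTRODUCTION \end{center}

Let $\F_q$ be a finite field of characteristic $p$, let $R=\F_q[t]$ and let $R_N$ be the set of polynomials of degree less than $N$. For integers $s,k\geq 1$, Vinogradov's mean value $J_{s,k}(N)$ is the number of solutions in $R_N^{2s}$ of
\begin{equation}\label{V}
x_1^j+\cdots+x_s^j=y_1^j+\cdots+y_s^j\qquad (1\le j\le k).
\end{equation}
The equation of degree $pj$ is the $p$th power of the equation of degree $j$, so only the degrees $j\le k$ prime to $p$ matter. Let $r$ be their number and $\kappa$ their sum. Then $J_{s,k}(N)$ is at least $q^{sN}$ and at least $q^{(2s-\kappa)N}$, and the {\em main conjecture} is the assertion that
\begin{equation}\label{MC}
J_{s,k}(N)\ll q^{\eps N}\left(q^{sN}+q^{(2s-\kappa)N}\right)\qquad\text{for all }s\ge 1\text{ and }\eps>0.
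\end{equation}

Over the integers, where $\kappa=k(k+1)/2$, the conjecture was proved by Wooley for $k=3$ (\cite{W1}) and by Bourgain, Demeter and Guth for $k\geq4$ (\cite{BDG}). Wooley's nested efficient congruencing gives a second proof, which also establishes (\ref{MC}) when $p>k$ (\cite[\S17]{W2}). He points out there that the case $p\le k$ is considerably more complicated, and the hypothesis $p>k$ is still present in the recent paper \cite{W3}. For arbitrary $p$, the bound (\ref{MC}) is known when $s\ge r(k+1)$, which is about twice the critical value $s=\kappa$. This is due to Kuo, Liu and Zhao (\cite{KLZ}) and to Liu and Wooley, whose unpublished work on small characteristic is used in \cite{LLW} and \cite{Ya}.

\smallskip

Here we prove (\ref{MC}) for all $p$, $k$ and $s$ (Theorem \ref{main}), and for every $s>\kappa$ we replace it by an asymptotic formula with a power saving (Theorem \ref{asym}). When $p\le k$ the power sums do not determine the elementary symmetric functions $e_j$, and there is a second natural analogue of the classical system:
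\begin{equation}\label{W}
e_j(x_1,\ldots,x_s)=e_j(y_1,\ldots,y_s)\qquad (1\le j\le k).
\end{equation}
We prove the main conjecture for (\ref{W}) as well; its critical exponent is $k(k+1)/2$ in every characteristic. We also extend to small characteristic Wooley's theorem on systems of polynomials with non-zero Wronskian (Theorem \ref{wron}).

\smallskip

When $p\le k$, the osculating spaces of $(x,\ldots,x^k)$ at two points need not be transverse; for $p=k=2$ all the tangents are parallel. If the redundant equations are discarded, translations act through additive polynomials instead of linear maps. We therefore work with subgroups instead of subspaces, and we show that two such subgroups are transverse as soon as the linear part of the translation has an invertible minor. The required minors turn out to be non-zero modulo every prime. The iteration that follows is due to Wooley (\cite{W2}), and we use it in the form given by Guo, Li, Yung and Zorin-Kranich (\cite{GLYZ}).

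\smallskip

The contents of the sections are the following. In section 1 we collect the formal properties of decoupling constants and we define transverse towers of groups. In section 2 we attach such a tower to each of the systems (\ref{V}) and (\ref{W}). In section 3 we prove a sharp decoupling inequality for every transverse tower, and in section 4 we deduce the mean value theorems.

\begin{center}
All the groups considered below are abelian, and $p$ is an arbitrary prime.
\end{center}

\section{Decoupling constants}

This section contains the definitions that we need and some elementary facts about them. The results of \S1.1 are standard in decoupling theory; we prove them in the form in which they will be used.

\subsection{The action of homomorphisms}

Let $G$ be a discrete torsion group and $\widehat G$ its compact dual, with its Haar probability measure. A {\em trigonometric polynomial} is a function $f(\chi)=\sum_{\xi\in G}\hat f(\xi)\chi(\xi)$ on $\widehat G$ whose {\em spectrum} $\{\xi\ |\ \hat f(\xi)\ne0\}$ is finite.

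\begin{Def}
Let $(S_i)$ be a finite family of subsets of $G$ and $s\ge1$. We denote by $\Dec_s(S_i)$ the least constant $D$ such that
$$
\Big\|\sum_i f_i\Big\|_{2s}^2\le D\sum_i\|f_i\|_{2s}^2
$$
for all trigonometric polynomials $f_i$ with spectrum in $S_i$.
\end{Def}

This constant is at most the number of sets. It does not increase when the sets are made smaller, and it does not change when they are all translated by the same element.

\begin{nota}\label{inj}
If $\psi:G\to G'$ is an injective homomorphism, then $\chi\mapsto\chi\circ\psi$ maps $\widehat{G'}$ onto $\widehat G$ and preserves the measures. Hence, if the coefficients of several trigonometric polynomials are transported by $\xi\mapsto\xi_0+\psi(\xi)$, the joint distribution of their absolute values does not change.
\end{nota}

\begin{lem}\label{hom}
Let $\psi:G\to G'$ be a homomorphism of torsion groups. Then
$$
\Dec_s(S_i)\le\Dec_s(\psi(S_i))\le\Dec_s(S_i+\ker\psi).
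$$
\end{lem}

\begin{proof}
Let $f_i$ have spectrum in $S_i$. For fixed $\chi_0\in\widehat G$, the function $\chi\mapsto f_i(\chi_0\cdot(\chi\circ\psi))$ on $\widehat{G'}$ has spectrum in $\psi(S_i)$. We apply the definition of $\Dec_s(\psi(S_i))$ to these functions and take the $L^s$ norm of both sides in $\chi_0$. The triangle inequality and the invariance of the measure give the first inequality.

Now let $f_i$ have spectrum in $\psi(S_i)$. Choose a finite subgroup $G_0\subseteq G$ whose image contains all these spectra, and put $\Gamma=G_0\cap\ker\psi$. The function $F_i(\chi)=\sum_{\xi\in G_0}\hat f_i(\psi(\xi))\chi(\xi)$ has spectrum in $S_i+\ker\psi$. It vanishes unless $\chi$ is trivial on $\Gamma$, and in that case $\chi=\chi'\circ\psi$ on $G_0$ for a character $\chi'$ of $\psi(G_0)$, and $F_i(\chi)=|\Gamma|f_i(\chi')$. So $\|F_i\|_{2s}^{2s}=|\Gamma|^{2s-1}\|f_i\|_{2s}^{2s}$, and the same holds for the sums. This gives the second inequality.
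\end{proof}

\subsection{Towers}

Until the end of section 3, we put $\OO=\F_q[[\pi]]$ and we write $v$ for its valuation. The valuation of a vector is the least valuation of its coordinates. A {\em ball of depth $n$} is a coset of $\pi^n\OO$ in $\OO$.

\begin{Def}\label{tower}
A {\em tower} of integer degrees $1=k_1<k_2<\cdots$ consists, for each $r\ge1$, of a torsion group $G_r$ with underlying set $\OO^r$ and neutral element $0$, a map $\gamma:\OO\to G_r$ and automorphisms $\tau_a$ of $G_r$, for $a\in\OO$. The group law is written additively, but it need not be coordinatewise addition. We require the following.
\begin{enumerate}
\item For $\lambda\in\OO$, the map $[\lambda]\xi=(\lambda^{k_1}\xi_1,\ldots,\lambda^{k_r}\xi_r)$ is an endomorphism of $G_r$, and
$$
\tau_{a+b}=\tau_a\tau_b,\qquad[\lambda]\tau_a=\tau_{\lambda a}[\lambda],\qquad\gamma(\lambda x)=[\lambda]\gamma(x),\qquad\gamma(a+x)=\gamma(a)+\tau_a\gamma(x).
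$$
\item For $m\le r$, the projection $\pr_m:G_r\to G_m$ on the first $m$ coordinates is a homomorphism compatible with $\gamma$ and with the $\tau_a$. Moreover $G_1=(\OO,+)$, with $\gamma(x)=x$ and $\tau_a$ the identity.
\item The coordinates of $\tau_a\xi$ are polynomials in $\xi_1,\ldots,\xi_r$ with coefficients in $\OO$ and without constant term.
\end{enumerate}
The tower is {\em transverse} if, for all $1\le m<r$ and every unit $a$, the last $m$ rows and the first $m$ columns of the linear part of $\tau_a:G_r\to G_r$ form a matrix which is invertible over $\OO$.
\end{Def}

\begin{notacion}
We put $\kappa_r=k_1+\cdots+k_r$ and $\kappa_0=0$. For a ball $I=a+\pi^n\OO$ we define
$$
H_I=\tau_a[\pi^n]G_r,\qquad\Theta_I=\gamma(a)+H_I,
$$
and we write $H^r_I$ and $\Theta^r_I$ when $r$ has to be specified. Finally, $D_r(n)=\Dec_{\kappa_r}(\Theta^r_I)$, where $I$ runs through the $q^n$ balls of depth $n$. Thus $1\le D_r(n)\le q^n$.
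\end{notacion}

By condition 1, the injective map $T(\xi)=\gamma(a)+\tau_a[\pi^n]\xi$ satisfies
\begin{equation}\label{resc}
T\left(\gamma(u)+\tau_u[\pi^d]G_r\right)=\gamma(a+\pi^nu)+\tau_{a+\pi^nu}[\pi^{n+d}]G_r.
\end{equation}
The case $d=0$ shows that $\Theta_I$ and $H_I$ do not depend on the choice of $a\in I$. In general, (\ref{resc}) says that $T(\Theta_U)=\Theta_{a+\pi^nU}$ for every ball $U$. In particular $\gamma(I)\subseteq\Theta_I$, and $\Theta_{I'}\subseteq\Theta_I$ if $I'\subseteq I$.

\begin{lem}\label{small}
If $\xi\in G_r$ and $v(\xi)\ge k_rd$, then $\xi\in H_U$ for every ball $U$ of depth $d$.
\end{lem}

\begin{proof}
Let $u\in U$. By condition 3 we have $v(\tau_{-u}\xi)\ge k_rd$, so $\tau_{-u}\xi\in[\pi^d]G_r$.
\end{proof}

\section{Vinogradov's systems in characteristic $p>0$}

\subsection{Two determinants}

\begin{lem}\label{pascal}
For all integers $n\ge0$ and $m\geq 1$, the matrix $\left(\binom{n+i}{j}\right)_{0\le i,j<m}$ has determinant $1$.
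\end{lem}

\begin{proof}
By the identity $\binom{n+i}{j}=\sum_l\binom il\binom n{j-l}$, it is a product of two unitriangular matrices.
\end{proof}

\begin{prop}\label{det}
Let $k_1<k_2<\cdots$ be the positive integers prime to $p$. For all $1\le m\le r$, the matrix
$$
\left(\binom{k_i}{k_j}\right)_{r-m<i\le r,\ 1\le j\le m}
$$
is invertible modulo $p$.
\end{prop}

\begin{proof}
Write $m=(p-1)l+m_0$ with $0\le m_0<p-1$. The integers $k_1,\ldots,k_m$ are the $b+pc$ with $1\le b\le p-1$ and $0\le c<l$, together with the $b+pl$ with $1\le b\le m_0$. Suppose that a combination
$$
P(n)=\sum_{b,c}\lambda_{b,c}\binom n{b+pc},\qquad\lambda_{b,c}\in\F_p,
$$
over these pairs vanishes on $X=\{k_{r-m+1},\ldots,k_r\}$. By Lucas' theorem, for $0\le u<p$ and $w\ge0$,
$$
P(u+pw)=\sum_{c=0}^lP_c(u)\binom wc,\qquad\text{where}\quad P_c(u)=\sum_b\lambda_{b,c}\binom ub.
$$
Each $P_c$ is a polynomial over $\F_p$ of degree less than $p$ which vanishes at $0$, and $\deg P_l\le m_0$.

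For $1\le u\le p-1$, the set $\{w\ |\ u+pw\in X\}$ consists of $l$ or $l+1$ consecutive integers, and the second case occurs for exactly $m_0$ values of $u$. For these values, Lemma \ref{pascal} gives $P_l(u)=0$. Thus $P_l$ has $m_0+1$ roots, and $P_l=0$. Applying Lemma \ref{pascal} to $l$ consecutive values of $w$, we now get $P_c(u)=0$ for all $c<l$ and all $u$. Hence every $P_c$ is zero. The polynomials $\binom ub$ have different degrees, so all the $\lambda_{b,c}$ are zero.
\end{proof}

\subsection{The tower of power sums}

Let $k_1<k_2<\cdots$ be the positive integers prime to $p$. We take $G_r=(\OO^r,+)$ and $\gamma(x)=(x^{k_1},\ldots,x^{k_r})$.

\begin{notacion}\label{pair}
Each integer $1\le n\le k_r$ can be written uniquely as $k_ip^e$. For $\xi\in G_r$ we put $\xi^{[n]}=\xi_i^{p^e}$, and for a polynomial $P=\sum_{n=0}^{k_r}c_nx^n\in\OO[x]$ we put
$$
\langle P,\xi\rangle=\sum_{n=1}^{k_r}c_n\xi^{[n]}.
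$$
\end{notacion}

This pairing is $\OO$-linear in $P$ and additive in $\xi$. It satisfies
$$
\langle P,\gamma(u)\rangle=P(u)-P(0),\qquad\langle P,[\lambda]\xi\rangle=\langle P(\lambda x),\xi\rangle,\qquad\langle P^p,\xi\rangle=\langle P,\xi\rangle^p,
$$
the last one whenever $p\deg P\le k_r$. We define $\tau_a$ by $(\tau_a\xi)_i=\langle(x+a)^{k_i},\xi\rangle$.

\begin{prop}\label{towerV}
These data form a transverse tower.
\end{prop}

\begin{proof}
We have $\langle P,\tau_a\xi\rangle=\langle P(x+a),\xi\rangle$ for $P=x^{k_i}$ by definition, for the other monomials by taking $p$th powers, and for all $P$ by linearity. The identities in condition 1 follow by pairing both sides with $P$, and they show that the additive map $\tau_a$ has inverse $\tau_{-a}$. Conditions 2 and 3 are clear from
$$
(\tau_a\xi)_i=\sum_{n=1}^{k_i}\binom{k_i}na^{k_i-n}\xi^{[n]}.
$$
The terms with $p\mid n$ have degree at least $2$ in $\xi$, so the linear part of $\tau_a$ has entries $\binom{k_i}{k_j}a^{k_i-k_j}$. If $a$ is a unit, its powers can be taken out of the rows and columns, and Proposition \ref{det} gives transversality.
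\end{proof}

\subsection{The tower of symmetric functions}

Now let $k_i=i$, and let $G_r$ be the multiplicative group of the series $\xi(z)=1+\xi_1z+\cdots+\xi_rz^r$ in $\OO[z]/(z^{r+1})$. It is killed by any power of $p$ greater than $r$, and $[\lambda]\xi=\xi(\lambda z)$. We put
$$
\gamma(x)=1+xz,\qquad\tau_a\xi=\xi\left(\frac z{1+az}\right).
$$
The coordinates of the product $\gamma(x_1)\cdots\gamma(x_s)$ are the elementary symmetric functions $e_j(x_1,\ldots,x_s)$.

\begin{prop}\label{towerW}
These data form a transverse tower.
\end{prop}

\begin{proof}
The maps $[\lambda]$ and $\tau_a$ are substitutions, so they respect products. The first three identities of condition 1 follow by composing substitutions, and the last one reads $(1+az)\left(1+xz/(1+az)\right)=1+(a+x)z$. Moreover
$$
(\tau_a\xi)_i=\sum_{j\le i}\binom{i-1}{j-1}(-a)^{i-j}\xi_j.
$$
This gives conditions 2 and 3, and transversality follows from Lemma \ref{pascal}.
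\end{proof}

\section{Decoupling for transverse towers}

In this section we fix a transverse tower, and we prove by induction on $r$ that $D_r(n)\ll q^{\eps n}$. Implied constants may depend on the tower, $q$, $r$ and $\eps$. In \S3.1 and \S3.2 we work under the following assumption.

\begin{hip}\label{ind}
We have $r\ge2$, and $D_m(n)\ll q^{\eps n}$ for all $1\le m<r$ and all $\eps>0$.
\end{hip}

We write $G=G_r$, $\kappa=\kappa_r$ and
$$
\rho_m=\frac{k_{r+1-m}}{k_m}\qquad(1\le m\le r).
$$
Observe that $\rho_1>\cdots>\rho_r$ and $\rho_{r+1-m}=1/\rho_m$. Two balls of positive depth are {\em separated} if they lie in different classes modulo $\pi$.

\subsection{Lowering the number of equations}

\begin{lem}\label{trans}
Let $I=a+\pi^A\OO$ and $J=b+\pi^B\OO$ be separated balls, $1\le m<r$, and $d\ge1$ an integer such that
\begin{equation}\label{step}
k_m(A+d)\le\min\left(k_{m+1}A,\ k_{r+1-m}B\right).
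\end{equation}
Let $I'$ run through the balls of depth $A+d$ contained in $I$, and let $\overline\Theta_{I'}$ be the image of $\Theta_{I'}$ in $G/H_J$. Then $\Dec_{\kappa_m}(\overline\Theta_{I'})\le D_m(d)$.
\end{lem}

\begin{proof}
Let $\psi:G\to G/H_J$ be the homomorphism induced by $\tau_a[\pi^A]$, and let $h$ be the right hand side of (\ref{step}).

\smallskip
{\bf Claim.} {\em If $\xi\in\ker\psi$, then $v(\pr_m\xi)\ge k_md$.}
\smallskip

Put $\zeta=[\pi^A]\xi$ and $\mu=v(\zeta)\ge1$. The coordinates $\zeta_i$ with $i>m$ have valuation at least $k_{m+1}A\ge h$. Since $\tau_{a-b}\zeta\in[\pi^B]G$, the last $m$ coordinates of $\tau_{a-b}\zeta$ have valuation at least $k_{r+1-m}B\ge h$.

Suppose that $\mu<h$, and reduce these last $m$ coordinates modulo $\pi^{\mu+1}$. The terms of degree at least $2$ in $\zeta$ disappear because $2\mu\ge\mu+1$, and so do the $\zeta_i$ with $i>m$. We are left with $M\pr_m\zeta\equiv0\pmod{\pi^{\mu+1}}$, where $M$ is invertible by transversality, as $a-b$ is a unit. Then $v(\zeta)>\mu$, which is absurd. So $v(\zeta)\ge h$, and $v(\xi_i)\ge h-k_iA\ge k_md$ for $i\le m$. The claim is proved.

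\smallskip
Let $U$ run through the balls of depth $d$. By the claim and Lemma \ref{small}, $\pr_m(\Theta_U+\ker\psi)\subseteq\Theta^m_U$. By (\ref{resc}), the family $(\overline\Theta_{I'})$ is a translate of the family $(\psi(\Theta_U))$. Using Lemma \ref{hom} for $\psi$ and then for $\pr_m$, we obtain
$$
\Dec_{\kappa_m}(\psi(\Theta_U))\le\Dec_{\kappa_m}(\Theta_U+\ker\psi)\le\Dec_{\kappa_m}(\Theta^m_U)=D_m(d).\qedhere
$$
\end{proof}

\subsection{Bilinear constants}

Suppose that for each ball $L$ of depth $n$ we are given a trigonometric polynomial $f_L$ with spectrum in $\Theta_L$. For a ball $I$ of depth at most $n$ we put
$$
f_I=\sum_{L\subseteq I}f_L,\qquad E_I=\sum_{L\subseteq I}\|f_L\|_{2\kappa}^2.
$$
Then $f_I$ has spectrum in $\Theta_I$.

\begin{Def}
For a real number $0\le s\le\kappa$ and integers $1\le A,B\le n$, let $\K_s(A,B;n)$ be the least constant $\K$ such that
$$
\int_{\widehat G}|f_I|^{2s}|f_J|^{2\kappa-2s}\le\K^\kappa E_I^sE_J^{\kappa-s}
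$$
for all families $(f_L)$ and all separated balls $I$, $J$ of depths $A$, $B$. Factors with exponent $0$ are omitted.
\end{Def}

Taking single characters, we see that these constants are at least $1$.

\begin{lem}\label{bil}
The bilinear constants satisfy:
\begin{enumerate}
\item[(a)] $\K_s(A,B;n)=\K_{\kappa-s}(B,A;n)$, and $\log\K_s(A,B;n)$ is convex in $s$.
\item[(b)] $\K_0(A,B;n)\le D_r(n-B)$.
\item[(c)] $\K_s(A,B;n)\le q^{3(A'-A)}\K_s(A',B;n)$ for $A\le A'\le n$.
\item[(d)] $D_r(n)\le1+q\sum_{j=1}^n\K_{\kappa/2}(1,1;j)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the definition and H\"older's inequality, and (b) from (\ref{resc}) and Remark \ref{inj}. For (c), we use $|f_I|^{2s}\le q^{2s(A'-A)}\sum_{I'}|f_{I'}|^{2s}$, where $I'$ runs through the $q^{A'-A}$ balls of depth $A'$ in $I$, together with $E_{I'}\le E_I$ and $2s+1\le3\kappa$.

For (d), we classify pairs of balls of depth $n$ by the smallest ball containing both:
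$$
|f_\OO|^2=\sum_L|f_L|^2+\sum_{j=0}^{n-1}\ \sum_P\ \sum_{I\ne J}f_I\overline{f_J}.
$$
Here $P$ has depth $j$, and $I,J\subseteq P$ have depth $j+1$. Rescaling $P$ to $\OO$ by (\ref{resc}) and Remark \ref{inj}, we get $\|f_If_J\|_\kappa\le\K_{\kappa/2}(1,1;n-j)(E_IE_J)^{1/2}$. Since $\sum_{I\ne J}(E_IE_J)^{1/2}\le qE_P$, the triangle inequality in $L^\kappa$ gives the result.
\end{proof}

\begin{prop}\label{conc}
If $1\le m<r$ and $A\le A'\le\min(n,\rho_mB+1)$, then for every $\eps>0$
$$
\K_{\kappa_m}(A,B;n)\ll q^{\eps n}\K_{\kappa_m}(A',B;n).
$$
\end{prop}

\begin{proof}
We first show that, if (\ref{step}) holds and $A+d\le n$, then
\begin{equation}\label{one}
\K_{\kappa_m}(A,B;n)\le D_m(d)\,\K_{\kappa_m}(A+d,B;n).
\end{equation}
Let $I$, $J$ and $I'$ be as in Lemma \ref{trans}. Fix $\chi_0\in\widehat G$ and let $\chi$ run through the dual of $G/H_J$. The function $\chi\mapsto f_{I'}(\chi_0\chi)$ has spectrum in $\overline\Theta_{I'}$, so
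$$
\|f_I(\chi_0\,\cdot)\|_{2\kappa_m}^2\le D_m(d)\sum_{I'}\|f_{I'}(\chi_0\,\cdot)\|_{2\kappa_m}^2.
$$
The weight $w=|f_J|^{2\kappa-2\kappa_m}$ satisfies $w(\chi_0\chi)=w(\chi_0)$, because the spectrum of $f_J$ lies in a coset of $H_J$. Taking norms in $L^{\kappa_m}(w\,d\chi_0)$, we obtain
$$
\left(\int|f_I|^{2\kappa_m}w\right)^{1/\kappa_m}\le D_m(d)\sum_{I'}\left(\int|f_{I'}|^{2\kappa_m}w\right)^{1/\kappa_m}.
$$
Since $\sum_{I'}E_{I'}=E_I$ and $\kappa_m\le\kappa$, this gives (\ref{one}).

Now we pass from $A$ to $A'$ in several steps. Let $A_1<A'$ be the current depth. If $A_1<k_m$ or $A_1+1>\rho_mB$, we increase it by one using Lemma \ref{bil} (c). This happens at most $k_m+1$ times. Otherwise we apply (\ref{one}) at depth $A_1$ with
$$
d=\min\left(\lfloor A_1/k_m\rfloor,\ \lfloor\rho_mB\rfloor-A_1,\ A'-A_1\right)\ge1,
$$
which satisfies (\ref{step}) because $k_{m+1}\ge k_m+1$. Each step of this kind, except possibly the last one, multiplies the depth by at least $1+1/(2k_m)$. So there are $O(\log2n)$ of them, and the sum of the values of $d$ is at most $n$. By Hypothesis \ref{ind}, the total loss is at most $C^{\log2n}q^{\eps n/2}\ll q^{\eps n}$, with $C$ independent of $n$.
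\end{proof}

\subsection{The decoupling theorem}

The following proof adapts the final iteration of \cite{GLYZ} to arbitrary degrees $k_i$.

\begin{teo}\label{dec}
For every transverse tower, every $r\ge1$ and every $\eps>0$, we have $D_r(n)\ll q^{\eps n}$.
\end{teo}

\begin{proof}
For $r=1$ the sets $\Theta_I=I$ are disjoint and $\kappa_1=1$, so $D_1(n)=1$ by orthogonality. We may therefore assume Hypothesis \ref{ind}. For $0<a,b<1$ and $0\le s\le\kappa$, we define
$$
\eta=\limsup_{n\to\infty}\frac{\log_qD_r(n)}n,\qquad Z_s(a,b)=\limsup_{n\to\infty}\frac{\log_q\K_s(\lceil an\rceil,\lceil bn\rceil;n)}n.
$$
We have $0\le\eta\le1$, and we must show that $\eta=0$.

By Lemma \ref{bil} (b) and (a), $Z_0(a,b)\le\eta(1-b)$, $Z_\kappa(a,b)\le\eta(1-a)$, and $\eta-Z_s(a,b)$ is concave in $s$, hence non-negative. By parts (d), (c) and (a) of the same lemma, $Z_{\kappa/2}(a,b)\ge\eta-3(a+b)$. A non-negative concave function on an interval is at most twice its value at the midpoint, so $0\le\eta-Z_s(a,b)\le6(a+b)$. Therefore
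$$
\Lambda_s(a,b)=\liminf_{u\to0^+}\frac{\eta-Z_s(ua,ub)}u
$$
is finite and non-negative for all $a,b>0$. It is concave in $s$ and homogeneous of degree one in $(a,b)$, and
$$
\Lambda_s(a,b)=\Lambda_{\kappa-s}(b,a),\qquad\Lambda_0(a,b)\ge\eta b.
$$
Moreover, Proposition \ref{conc} gives
\begin{equation}\label{mono}
\Lambda_{\kappa_m}(a,1)\ge\Lambda_{\kappa_m}(\rho_m,1)\qquad\text{for }1\le m<r\text{ and }0<a\le\rho_m.
\end{equation}

Put $u_0=\eta$ and $u_m=\Lambda_{\kappa_m}(\rho_m,1)$ for $1\le m<r$. For $1\le m\le r$, put
$$
\Delta_m=\kappa-\kappa_{r-m}-\kappa_{m-1},\qquad\vartheta_m=k_m/\Delta_m.
$$
The number $\kappa-\kappa_{r-m}$ is the sum of the $m$ largest degrees, so it is at least $\kappa_m$, and $0<\vartheta_m\le1$. We also have $\Delta_m=\Delta_{r+1-m}$, whence $\vartheta_m\rho_m=\vartheta_{r+1-m}$. Finally, $\vartheta_r=1$ and $\vartheta_1=1/k_r<1$.

Fix $1\le m<r$ and consider the concave function $s\mapsto\Lambda_s(\rho_m,1)$. Its value at $\kappa_{m-1}$ is at least $u_{m-1}$: for $m=1$ this is the bound for $\Lambda_0$, and for $m>1$ it is (\ref{mono}), since $\rho_m<\rho_{m-1}$. Its value at $\kappa-\kappa_{r-m}$ is
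$$
\Lambda_{\kappa_{r-m}}(1,\rho_m)=\rho_m\Lambda_{\kappa_{r-m}}(\rho_{r+1-m},1)\ge\rho_mu_{r-m},
$$
again by (\ref{mono}). As $\kappa_m=(1-\vartheta_m)\kappa_{m-1}+\vartheta_m(\kappa-\kappa_{r-m})$, concavity gives
$$
u_m\ge(1-\vartheta_m)u_{m-1}+\vartheta_{r+1-m}u_{r-m}.
$$
Adding these inequalities for $1\le m<r$ and using $\vartheta_r=1$, we get
$$
\sum_{m=1}^{r-1}u_m\ \ge\ \sum_{j=0}^{r-2}(1-\vartheta_{j+1})u_j+\sum_{j=1}^{r-1}\vartheta_{j+1}u_j\ =\ (1-\vartheta_1)\eta+\sum_{j=1}^{r-1}u_j.
$$
The $u_j$ are finite and $\vartheta_1<1$, so $\eta=0$.
\end{proof}

\section{Mean values}

In this section, implied constants may depend on $q$, $s$, $\eps$ and the system of equations, but not on $N$.

\subsection{The main conjecture}

\begin{prop}\label{weights}
Consider a transverse tower, and let $X\subseteq\OO$ be a non-empty set whose elements are pairwise incongruent modulo $\pi^N$. For all complex numbers $c_x$, the function $f(\chi)=\sum_{x\in X}c_x\chi(\gamma(x))$ on $\widehat{G_r}$ satisfies
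$$
\int|f|^{2s}\ll q^{\eps N}\left(1+|X|^{s-\kappa_r}\right)\Big(\sum_{x\in X}|c_x|^2\Big)^s\qquad(s\ge1,\ \eps>0),
$$
uniformly in $X$ and in the $c_x$.
\end{prop}

\begin{proof}
Each ball $L$ of depth $N$ contains at most one $x\in X$, and then $\gamma(x)\in\Theta_L$. So the case $s=\kappa_r$ is contained in Theorem \ref{dec}. The case $s<\kappa_r$ follows by H\"older's inequality, and the case $s>\kappa_r$ from the bound $|f|^2\le|X|\sum|c_x|^2$.
\end{proof}

\begin{teo}\label{main}
Let $\F_q$ be any finite field, $p$ its characteristic, $s,k\ge1$ integers and $\eps>0$.
\begin{enumerate}
\item If $\kappa$ is the sum of the integers $1\le j\le k$ prime to $p$, then
$$
\max\left(q^{sN},q^{(2s-\kappa)N}\right)\le J_{s,k}(N)\ll q^{\eps N}\left(q^{sN}+q^{(2s-\kappa)N}\right).
$$
\item The number of solutions of (\ref{W}) in $R_N^{2s}$ satisfies the same inequalities with $\kappa=k(k+1)/2$.
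\end{enumerate}
\end{teo}

\begin{proof}
We take $\pi=t$, $X=R_N$ and $c_x=1$. In the first case we use the tower of Proposition \ref{towerV}, with $r$ the number of $j\le k$ prime to $p$. In the second we use the tower of Proposition \ref{towerW}, with $r=k$. In both cases $\kappa=\kappa_r$, and the system says that $\sum_i\gamma(x_i)=\sum_i\gamma(y_i)$ in $G_r$. By orthogonality the number of solutions is $\int|f|^{2s}$, so the upper bound follows from Proposition \ref{weights}.

There are $q^{sN}$ solutions with $x_i=y_i$ for all $i$. Moreover, the $j$th coordinate of $\sum_i\gamma(x_i)$ belongs to $R_{k_jN}$, so this sum takes at most $q^{\kappa N}$ values, and the Cauchy--Schwarz inequality gives the other lower bound.
\end{proof}

\begin{cor}
Let $F$ be a global function field with constant field $\F_q$, and let $X$ be the Riemann--Roch space of a divisor of degree $N\ge0$. The number of solutions of (\ref{V}), or of (\ref{W}), in $X^{2s}$ is $\ll_F q^{\eps N}(|X|^s+|X|^{2s-\kappa})$, with $\kappa$ as in Theorem \ref{main}.
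\end{cor}

\begin{proof}
Fix a place of $F$, with uniformizer $\pi$. The equations are homogeneous, so we may multiply $X$ by a power of $\pi$ and assume that its non-zero elements have valuation between $0$ and $N$. Then the elements of $X$ are incongruent modulo $\pi^{N+1}$, and Proposition \ref{weights} applies in the completion.
\end{proof}

\begin{nota}
There are also sparse translation invariant sets of exponents in characteristic $p$, such as $\{1,p+1,p^2+1,p^3+1\}$. The analogue of Proposition \ref{det} can fail for them, as it does in this example with $m=2$, and we make no claim about their critical exponents.
\end{nota}

\subsection{Systems of polynomials}

In the rest of the paper, $k_1<k_2<\cdots$ are the positive integers prime to $p$, and $\gamma$ and $\kappa_r$ refer to the tower of power sums. The Hasse derivatives of a polynomial $\varphi$ are defined by $\varphi(x+u)=\sum_n\partial_n\varphi(x)u^n$. For $\varphi_1,\ldots,\varphi_r\in R[x]$ we put
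$$
W=\det\left(\partial_{k_j}\varphi_i\right)_{1\le i,j\le r}.
$$
If $p>r$, this is a non-zero multiple of the Wronskian used in \cite[Th. 17.1]{W2}. If $p\le r$, that Wronskian vanishes identically, whereas $W=1$ for $\varphi_i=x^{k_i}$. By Theorem \ref{main}, this example also shows that the range of $s$ in the next result cannot be extended in general.

\begin{teo}\label{wron}
If $W\ne0$ and $1\le s\le\kappa_r$, the number of solutions in $R_N^{2s}$ of
$$
\varphi_j(x_1)+\cdots+\varphi_j(x_s)=\varphi_j(y_1)+\cdots+\varphi_j(y_s)\qquad(1\le j\le r)
$$
is $O(q^{(s+\eps)N})$ for every $\eps>0$.
\end{teo}

\begin{proof}
Write $\varphi=(\varphi_1,\ldots,\varphi_r)$ and $f_X(\chi)=\sum_{x\in X}\chi(\varphi(x))$. Fix $\delta>0$. By H\"older's inequality, it is enough to show that $\|f_{R_N}\|^2_{2\kappa_r}\ll_\delta q^{(1+3\delta)N}$.

There is a constant $C$ such that $\deg W(x)\le CN$ for all $x\in R_N$. Fix a finite set of more than $C/\delta$ monic irreducible polynomials. If $W(x)\ne0$, one of them, say $\pi$, satisfies $v_\pi(W(x))\le w$, where $w=\lfloor\delta N/\deg\pi\rfloor$. Since $W$ has $O(1)$ zeros, it is enough to bound $\|f_X\|_{2\kappa_r}^2$ for a set $X\subseteq R_N$ on which this holds with a fixed $\pi$. Let $\OO$ be the completion of $R$ at $\pi$.

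\smallskip
{\bf Claim.} {\em Let $a\in X$, $A\ge2w+2k_r$ and $1\le d\le A/(2k_r)$. If $I'$ runs through the balls of depth $A+d$ in $a+\pi^A\OO$, then $\Dec_{\kappa_r}(\varphi(I'))\le D_r(d)$.}
\smallskip

With Notation \ref{pair}, put $\Phi(\zeta)=\sum_{n=1}^{k_r}\partial_n\varphi(a)\zeta^{[n]}$. This map is additive, and its linear part has determinant $W(a)$. Let $\psi:G_r\to(\OO/\pi^{(k_r+1)A})^r$ be the homomorphism induced by $\Phi\circ[\pi^A]$. By Taylor's formula,
$$
\varphi(a+\pi^Au)\equiv\varphi(a)+\psi(\gamma(u))\pmod{\pi^{(k_r+1)A}}.
$$
Let $\xi\ne0$ belong to $\ker\psi$, and put $\zeta=[\pi^A]\xi$ and $\mu=v(\zeta)\ge A>w$. The linear part of $\Phi(\zeta)$ has valuation at most $\mu+w<2\mu$, and the other terms have valuation at least $2\mu$. Hence $(k_r+1)A\le\mu+w$, and $v(\xi)\ge\mu-k_rA\ge A-w\ge k_rd$. By Lemma \ref{small}, $\Theta_U+\ker\psi=\Theta_U$ for all balls $U$ of depth $d$. Lemma \ref{hom} now gives $\Dec_{\kappa_r}(\varphi(I'))\le\Dec_{\kappa_r}(\psi(\Theta_U))\le D_r(d)$, as claimed.

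\smallskip
We split $X$ according to the balls of depth $2w+2k_r$, at the cost of their number, which is $O_\delta(q^{2\delta N})$. If this depth is less than $N$, we reach depth $N$ by $O(\log 2N)$ applications of the claim. By Theorem \ref{dec}, these cost $O_\delta(q^{\delta N})$ altogether. Each of the final balls contains at most one element of $X$, so $\|f_X\|_{2\kappa_r}^2\ll_\delta q^{3\delta N}|X|$.
\end{proof}

\subsection{The asymptotic formula}

Let $K_\infty=\F_q((1/t))$, with $|\alpha|=q^{\deg\alpha}$, and let $\|\alpha\|$ be the distance from $\alpha$ to $R$. The group $\mathbb T=\{|\alpha|<1\}\cong K_\infty/R$ is given measure $1$. Let $e$ be the standard character of $K_\infty$, defined by the coefficient of $t^{-1}$. Recall that the characters of $R$ are the maps $x\mapsto e(\alpha x)$, and that such a character is trivial on $R_n$ if and only if $\|\alpha\|<q^{-n}$. The symbol $\E$ denotes an average.

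We need an estimate of Weyl type. Estimates of this kind in small characteristic are proved in \cite{LLW}. We deduce ours from Theorem \ref{main} by Vinogradov's classical shift $x\mapsto x+yz$ (see \cite[\S8.5]{IK}).

\begin{lem}\label{top}
Let $k=k_r$. There is a constant $C=C(k)$ with the following property. Let $\delta>0$, let $N$ be large in terms of $\delta,q,k$, and let $P=\alpha x^k+\cdots\in K_\infty[x]$ have degree at most $k$. If $|\E_{x\in R_N}e(P(x))|\ge q^{-\delta N}$, there is a non-zero $g\in R$ with
$$
\deg g\le C\delta N,\qquad\|g\alpha\|\le q^{(C\delta-k)N}.
$$
\end{lem}

\begin{proof}
Put $\kappa=\kappa_r$ and $M=\lfloor N/2\rfloor$. Since $yz\in R_N$ for $y,z\in R_M$, there is an $x$ such that $|\E_{y,z\in R_M}e(P(x+yz))|\ge q^{-\delta N}$. For each $\beta$, the map $w\mapsto e(\beta w^p)$ is a character of $R$, so it equals $e(\beta'w)$ for some $\beta'$. Hence $e(P(x+w))=e(P(x))\,e(\sum_{i\le r}\beta_iw^{k_i})$ for all $w\in R$, with $\beta_r=\alpha$.

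Put $B(\xi,\zeta)=e(\sum_i\beta_i\xi_i\zeta_i)$. Let $\nu$ be the distribution of $\gamma(y)$ for $y\in R_M$, and $\mu$ that of $\sum_{i\le\kappa}(\gamma(y_i)-\gamma(y_i'))$ for $y_i,y_i'\in R_M$. The measure $\mu$ is supported on the group $\mathcal B=\prod_iR_{k_iM}$, of order $q^{\kappa M}$. By the Cauchy--Schwarz inequality and Theorem \ref{main},
$$
\mu(\xi)\le\mu(0)=q^{-2\kappa M}J_{\kappa,k}(M)\le q^{\delta N}/|\mathcal B|.
$$
Two applications of H\"older's inequality, followed by this bound, give
$$
q^{-4\kappa^2\delta N}\le\Big|\E_{\xi\sim\nu}\E_{\zeta\sim\nu}B\Big|^{4\kappa^2}\le\E_{\xi\sim\mu}\Big|\E_{\zeta\sim\nu}B\Big|^{2\kappa}\le q^{\delta N}\E_{\zeta\sim\mu}\E_{\xi\in\mathcal B}B.
$$
The average over $\xi$ is $0$ or $1$, and it is $0$ unless $\zeta_r$ belongs to the $\F_q$-subspace $V=\{w\in R_{kM}\ |\ \|\alpha w\|<q^{-kM}\}$. Using the bound for $\mu$ again, we see that $V$ has codimension $c\le(4\kappa^2+2)\delta N$ in $R_{kM}$.

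We take $C=16\kappa^2+10$, so that $2c+1+k\le C\delta N/2$ for large $N$. If $2c+1>kM$, then $C\delta\ge k$ and $g=1$ works. Otherwise put $l=kM-2c-1$. The conditions $g\in V$ and $t^lg\in V$ are at most $2c$ linear conditions on $g\in R_{2c+1}$, so they have a non-zero solution. The first one gives $q^l\|g\alpha\|<1$, whence $q^l\|g\alpha\|=\|t^lg\alpha\|<q^{-kM}$. Therefore $\|g\alpha\|<q^{2c+1+k-kN}$.
\end{proof}

For $\alpha\in(K_\infty/R)^r$, we write $S_N(\alpha)=\E_{x\in R_N}e(\sum_{i\le r}\alpha_ix^{k_i})$.

\begin{prop}\label{weyl}
There is a constant $C=C(k_r)$ such that, if $\delta>0$, $N$ is large in terms of $\delta,q,r$, and $|S_N(\alpha)|\ge q^{-\delta N}$, then some non-zero $g\in R$ satisfies
$$
\deg g\le C\delta N,\qquad\|g\alpha_i\|\le q^{(C\delta-k_i)N}\quad(1\le i\le r).
$$
\end{prop}

\begin{proof}
We may assume that $\delta$ is small in terms of $k_r$, since otherwise $g=1$ works with a large $C$. We use decreasing induction on $m$. Suppose that $g$ satisfies the inequalities for all $i>m$, with a constant $C_1\ge1$; for $m=r$ we take $g=1$.

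Put $N'=\lfloor(1-2C_1\delta)N\rfloor\ge N/2$. For $x\in R_N$ and $y\in R_{N'}$ we have $gy\in R_N$, and $(x+gy)^{k_i}-x^{k_i}=gY$ with $Y\in R$ and $|Y|\le q^{N'+(k_i-1)N}$. If $i>m$, then $\|g\alpha_iY\|\le q^{-C_1\delta N}<q^{-1}$, so $e(\alpha_i(x+gy)^{k_i})$ does not depend on $y$. Therefore, for some $x$,
$$
\Big|\E_{y\in R_{N'}}e\Big(\sum_{i\le m}\alpha_i(x+gy)^{k_i}\Big)\Big|\ge q^{-\delta N}\ge q^{-2\delta N'}.
$$
Lemma \ref{top} gives $g'\ne0$ with $\deg g'=O(\delta N)$ and $\|g'g^{k_m}\alpha_m\|\le q^{(O(\delta)-k_m)N}$, where the constants depend only on $k_r$. Then $g'g^{k_m}$ satisfies the inequalities for all $i\ge m$, with a larger constant.
\end{proof}

\begin{teo}\label{asym}
Let $k\ge1$, let $\kappa$ be the sum of the integers $1\le j\le k$ prime to $p$, and let $s>\kappa$. There are constants $\mathfrak c>0$ and $\delta'>0$ such that
$$
J_{s,k}(N)=\left(\mathfrak c+O(q^{-\delta'N})\right)q^{(2s-\kappa)N}.
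$$
\end{teo}

\begin{proof}
Let $r$ be such that $\kappa=\kappa_r$. By orthogonality and Theorem \ref{main},
\begin{equation}\label{crit}
J_{s,k}(N)=q^{2sN}\int|S_N|^{2s},\qquad\int|S_N|^{2\kappa}\ll q^{(\eps-\kappa)N}.
\end{equation}
Let $\Omega=(\F_q(t)/R)^r\times K_\infty^r$, with the product of the counting measure and the Haar measure. For $(\omega,\beta)\in\Omega$, let $g$ be the least common denominator of the $\omega_i$. We define the {\em height} of $(\omega,\beta)$ as $\max(\deg g,\deg\beta_1,\ldots,\deg\beta_r)$, and we put
$$
T(\omega,\beta)=\E_{x\bmod g}e\Big(\sum_i\omega_ix^{k_i}\Big)\cdot\int_{\mathbb T}e\Big(\sum_i\beta_iu^{k_i}\Big)du.
$$
Let $\Omega_h$ be the set of points of height at most $h$. For $N\ge4$, we map $\Omega_{N/4}$ to $(K_\infty/R)^r$ by $\alpha_i=\omega_i+t^{-k_iN}\beta_i$, and we call the image $\mathfrak M$.

Two different values of $\omega$ are at distance at least $q^{-N/2}$, while $|t^{-k_iN}\beta_i|\le q^{-3N/4}$. So this map is injective, and it multiplies measures by $q^{-\kappa N}$. On each coset of $R_{\deg g}$ in $R_N$, the variable $x$ runs through a complete system of residues modulo $g$. Moreover, $e(\sum\beta_iu^{k_i})$ does not change when $u\in\mathbb T$ is modified by an element of absolute value less than $q^{\deg g-N}$. Taking $u=x/t^N$, we obtain
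\begin{equation}\label{major}
S_N(\alpha)=T(\omega,\beta)\qquad\text{on }\Omega_{N/4}.
\end{equation}

Put $\delta=1/(5C)$, with $C$ as in Proposition \ref{weyl}. For large $N$, we have $|S_N(\alpha)|<q^{-\delta N}$ unless $\alpha$ is the image of a point of height at most $N/5$. By (\ref{crit}),
$$
\int_{\alpha\notin\mathfrak M}|S_N|^{2s}\ll q^{(\eps-2\delta(s-\kappa)-\kappa)N}.
$$
Taking $N=4h$ in (\ref{major}), we also get $|T|<q^{-4\delta h}$ at the points of height exactly $h$, for large $h$. With the same choice of $N$, (\ref{crit}) gives $\int_{\Omega_h}|T|^{2\kappa}\ll q^{4\eps h}$. Hence the points of height $h$ contribute $O(q^{4(\eps-2\delta(s-\kappa))h})$ to
$$
\mathfrak c=\int_\Omega|T|^{2s},
$$
which is the product of the usual singular series and singular integral.

We choose $\eps=\delta'=\delta(s-\kappa)$. Then $\mathfrak c$ is finite, and
$$
\int_{\mathfrak M}|S_N|^{2s}=q^{-\kappa N}\int_{\Omega_{N/4}}|T|^{2s}=q^{-\kappa N}\left(\mathfrak c+O(q^{-\delta'N})\right).
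$$
The complement of $\mathfrak M$ contributes $O(q^{-(\kappa+\delta')N})$. Finally, $T=1$ on $\{0\}\times\mathbb T^r$, so $\mathfrak c\ge1$.
\end{proof}

\begin{thebibliography}{GLYZ}

\bibitem[BDG]{BDG} J. Bourgain, C. Demeter and L. Guth, {\em Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) 184 (2016), 633--682.

\bibitem[GLYZ]{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, {\em A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. 143 (2021), 1983--1998.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, {\em Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem[KLZ]{KLZ} W. Kuo, Y.-R. Liu and X. Zhao, {\em Multidimensional Vinogradov-type estimates in function fields}, Canad. J. Math. 66 (2014), 844--873.

\bibitem[LLW]{LLW} T. H. L\^e, Y.-R. Liu and T. D. Wooley, {\em Equidistribution of polynomial sequences in function fields, with applications}, arXiv:1311.0892.

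\bibitem[W1]{W1} T. D. Wooley, {\em The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. 294 (2016), 532--561.

\bibitem[W2]{W2} T. D. Wooley, {\em Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) 118 (2019), 942--1016.

\bibitem[W3]{W3} T. D. Wooley, {\em The main conjecture for a Vinogradov subsystem}, arXiv:2610.05515.

\bibitem[Ya]{Ya} S. Yamagishi, {\em The asymptotic formula for Waring's problem in function fields}, arXiv:1509.01535.

\end{thebibliography}

\end{document}
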